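\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}\,}
\newcommand{\diam}{\mathrm{diam}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tl}{(\partial_t-\Delta)}

\title{Ancient solutions to the Ricci flow with positive isotropic curvature asymptotic to polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $\kappa$-noncollapsed ancient solutions to the Ricci flow with positive curvature operator whose asymptotic shrinker is a product of arbitrarily many round spheres and a Euclidean space. Every pointed Euclidean simplex without obtuse dihedral angles is the large scale limit of such a solution on a sphere. Every irreducible simplicial cone without obtuse dihedral angles is the large scale limit of such a steady soliton. The compact examples exist in all dimensions $n\ge5$, the solitons in all dimensions $n\ge 6$, and the number of parameters grows quadratically in $n$. In particular, ancient solutions with PIC, unlike those with uniformly PIC, are not governed by cylinders.
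\end{abstract}

\tableofcontents

\section{Introduction}

Singularities of the Ricci flow on closed manifolds are modeled on ancient solutions, and by Perelman's work \cite{P} these models are $\kappa$-noncollapsed. Classifying them is therefore a basic problem. In dimension $3$ it has been solved by Brendle \cite{B0} and Brendle--Daskalopoulos--Sesum \cite{BDS}. Up to quotients, the nonflat $\kappa$-solutions are the shrinking sphere, the shrinking cylinder, the Bryant soliton and Perelman's oval.

In higher dimensions one needs a curvature condition. The most successful one is positive isotropic curvature (PIC), under which Ricci flow with surgery has been constructed in \cite{H97,B1,BT}. The singularity models that occur there have \emph{uniformly} PIC, meaning that the isotropic curvatures are bounded below by a fixed positive multiple of the scalar curvature. For these the three-dimensional picture persists.

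\begin{thm}[Brendle--Naff \cite{BN}, Cho--Li \cite{CL}, Brendle--Tsiamis \cite{BT}]\label{thm:known}
For $n\ge4$, a complete, noncompact, $\kappa$-noncollapsed ancient solution with uniformly PIC is a shrinking cylinder $S^{n-1}\times\R$, a quotient of it, or the Bryant soliton.
\end{thm}

The compact counterpart is due to Brendle--Daskalopoulos--Naff--Sesum \cite{BDNS}. The K\"ahler case is even more rigid: noncollapsed ancient solutions with nonnegative bisectional curvature are locally symmetric \cite{CL,Li}.

What happens if the uniformity is dropped? Cho and Li \cite[Section 7]{CL} conjectured that ancient solutions with weakly PIC have weakly PIC$_2$, and that the shrinkers among them are quotients of $N\times\R^k$ with $N$ a compact symmetric space. For nonnegative curvature operator this list of shrinkers is known \cite{MW}. Any classification must then decide which of them occur as asymptotic shrinkers of solutions with PIC, and in how many ways.

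The known noncollapsed examples with positive curvature operator include Lai's flying wings \cite{Lai}, the ovals of Buttsworth \cite{Bu} and Haslhofer \cite{Has}, the steady solitons of Chan--Lai--Lee \cite{CLL}, which are parametrized by the Ricci eigenvalues at the tip, and the $O(p)\times O(q)$-invariant steady solitons of Lavoyer--Peachey \cite{LP}. See \cite{DDSZ,De} for recent work toward their classification. As far as we know, whenever the asymptotic shrinker of such a solution has been identified, it is a sphere or a generalized cylinder $S^m\times\R^{n-m}$, and the known families have fewer than $n$ parameters. We show that both features are special.

Fix integers $l\ge2$ and $m_1,\dots,m_l\ge2$. Let $P\subset\R^k$ be a convex polyhedron with $l$ facets and with the origin in its interior, and put
\[
n=m_1+\dots+m_l+k,\qquad G=O(m_1+1)\times\dots\times O(m_l+1).
\]
We call $P$ \emph{non-obtuse} if its inward facet normals have pairwise nonpositive inner products, that is, if no dihedral angle exceeds $\pi/2$. We call it \emph{irreducible} if it is not an orthogonal product. Given a $\kappa$-solution, $q_t$ denotes any point at time $t$ whose reduced distance from a fixed base point is at most $n/2$.

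Our first main result is the following.

\begin{thm}\label{thm:main1}
Let $k=l-1$ and let $P$ be a non-obtuse simplex. Then there is a $G$-invariant $\kappa$-solution $(M,g(t))_{t\le0}$ on $M=S^n$ with positive curvature operator such that, as $t\to-\infty$,
\begin{enumerate}[label=(\roman*)]
\item $(M,|t|^{-1}g(t),q_t)$ converges smoothly to $S^{m_1}\times\dots\times S^{m_l}\times\R^k$, where the $i$-th sphere has radius $\sqrt{2(m_i-1)}$;
\item $(M,t^{-2}g(t),q_t)$ converges to $(P,0)$ in the pointed Gromov--Hausdorff sense.
\end{enumerate}
\end{thm}

The first case is a one-parameter family of solutions on $S^5$ with asymptotic shrinker $S^2\times S^2\times\R$. So a single flat direction does not force a solution with PIC to have necks.

The solutions are approximately warped products over $|t|P$. The squared radius $\phi_i$ of the $i$-th sphere is almost affine and vanishes on the $i$-th facet. As in Perelman's construction of the oval \cite{P2}, we take a limit of flows with longer and longer lifetimes. The difficulty is to show that the limit remembers $P$, and does not degenerate into a product or an oval. The main point is an approximate conservation law, Proposition \ref{prop:gram}, for the Gram matrix of the gradients $\na\phi_i$. Nonnegative curvature makes each $\phi_i$ almost concave. For a simplex, a positive combination of the $\phi_i$ is constant initially and stays almost constant. Together these facts force every $\phi_i$ to stay almost affine, with errors that do not depend on the lifetime.

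Our second main result concerns noncompact solutions. It is obtained by following a vertex of a simplex backward in time.

\begin{thm}\label{thm:main2}
Let $k=l$ and let $P$ be a translate of an irreducible non-obtuse simplicial cone. Then there is a complete, $\kappa$-noncollapsed, $G$-invariant steady gradient Ricci soliton $(M,g)$ with bounded positive curvature operator, diffeomorphic to $\R^n$, whose Ricci flow satisfies (i) and (ii) of Theorem \ref{thm:main1}.
\end{thm}

By (ii), the pointed polyhedron is an invariant of the solution, up to similarity. This has the following consequences.

\begin{cor}\label{cor:main}
\begin{enumerate}[label=(\alph*)]
\item If $n\ge5$ and $l=\lfloor (n+1)/3\rfloor$, then $S^n$ carries a family of pairwise non-homothetic $\kappa$-solutions with positive curvature operator, indexed by $l(l+1)/2-2$ real parameters.
\item If $n\ge6$ and $l=\lfloor n/3\rfloor$, then $\R^n$ carries a family of pairwise non-homothetic $\kappa$-noncollapsed steady solitons with positive curvature operator, indexed by $l(l+1)/2-1$ real parameters.
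\item If $n=l(m+1)$ with $l,m\ge2$, then there is a one-parameter family of pairwise non-homothetic solitons of this kind whose Ricci tensor at the tip is a multiple of the metric.
\end{enumerate}
\end{cor}

Thus, even after normalizing the scale, the Ricci eigenvalues at the tip do not determine a positively curved noncollapsed steady soliton. They do not even characterize the Bryant soliton.

Our examples have collapsed relatives. Fateev's solution on $S^3$ \cite{Fa} has two circle fibers over an interval, and Bourni--Langford--Tinaglia \cite{BLT} constructed collapsed ancient mean curvature flows out of polytopes. Our initial manifolds are intersections of quadrics of the kind used for moment-angle manifolds \cite{BP}. Comparing the gradient of a warping function with the Bryant profile, as we do in Lemma \ref{lem:bryant}, goes back to the rotationally symmetric setting; see \cite{B0}.

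Section 2 collects notation and known results. Section 3 contains the two estimates along the flow, and Section 4 their geometric consequences. Theorem \ref{thm:main1} is proved in Section 5, and Theorem \ref{thm:main2} and Corollary \ref{cor:main} in Section 6. Section 7 discusses sharpness and what remains open.

\section{Preliminaries}

\subsection{Ancient solutions}

We write $R$ for the scalar curvature.

\begin{defn}
A metric is $\kappa$-noncollapsed if $\Vol B(x,r)\ge\kappa r^n$ whenever $|\Rm|\le r^{-2}$ on $B(x,r)$. A $\kappa$-solution is a complete nonflat Ricci flow on $(-\infty,0]$ with bounded nonnegative curvature operator, all of whose time slices are $\kappa$-noncollapsed.
\end{defn}

We use the following standard results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:BW} \cite{BW} The Ricci flow of a closed manifold with $\Rm>0$ shrinks to a round point in finite time.
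\item\label{F:vol} \cite[11.6]{P} For each $w>0$ there is $C=C(n,w)$ with the following property. If a closed Ricci flow on $[t-C,t]$ has $\Rm\ge0$ and $\Vol B_{g(t)}(x,1)\ge w$, then $R(x,t)\le C$.
\item\label{F:shr} \cite[11.2]{P} On a $\kappa$-solution, $R(q_t,t)\le C/|t|$. Along any sequence $t\to-\infty$, a subsequence of $(M,|t|^{-1}g(t),q_t)$ converges smoothly to a shrinker, $\Ric+\na^2f=g/2$.
\item\label{F:smp} \cite[Section 8]{H86}, \cite[Chapter 6]{CLN} Along a complete Ricci flow with $\Rm\ge0$, every time is followed by an interval on which the image of $\Rm$ is a parallel bundle of Lie subalgebras of $\Lambda^2TM$. If $\Rm>0$ at one time, then $\Rm>0$ at all later times.
\item\label{F:har} \cite{H93a} On a complete ancient flow with bounded $\Rm\ge0$ we have, for $t<t'$,
\[
R(x,t)\le R(x',t')\exp\Big(\frac{d_{g(t)}(x,x')^2}{2(t'-t)}\Big).
\]
\item\label{F:et} \cite{H93b} A complete, simply connected, eternal flow with bounded $\Rm>0$, on which $R$ attains its spacetime maximum, is a steady gradient soliton.
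\item\label{F:cpt} Suppose that in Hamilton's compactness theorem \cite{H95} a fixed compact group acts isometrically on each flow, with locally uniformly bounded Killing fields. Then a subsequence of the actions converges smoothly, and by \cite{GK} the comparison maps can be chosen equivariant.
\item\label{F:bry} \cite[Chapter 1]{CCG} For $m\ge 2$, the Bryant soliton $dr^2+\alpha(r)^2g_{S^m}$ on $\R^{m+1}$ has positive sectional curvature, $\alpha'>0$, and $\alpha\alpha'$ tends to a positive constant as $r\to\infty$.
\end{enumerate}

\subsection{Non-obtuse polyhedra}

There are unique vectors $v_i\in\R^k$ such that
\[
P=\{y:\la v_i,y\ra+\beta_i\ge0,\ i=1,\dots,l\},\qquad \beta_i:=2(m_i-1).
\]
Put $A_{ij}=\la v_i,v_j\ra$. We assume throughout that $A_{ij}\le0$ for $i\ne j$, and that we are in one of two cases.
\begin{itemize}
\item \emph{Simplex case.} Here $k=l-1$, any $k$ of the $v_i$ form a basis, and $\sum\lambda_iv_i=0$ for some $\lambda_i>0$.
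\item \emph{Cone case.} Here $k=l$, the $v_i$ form a basis, and $P$ is irreducible.
\end{itemize}
In both cases $A$ is irreducible, that is, the graph whose edges are the pairs with $A_{ij}<0$ is connected. For a simplex this holds because a connected component $I$ satisfies $\sum_{i\in I}\lambda_iv_i=0$.

We also recall an elementary fact:
\begin{equation}\label{eq:stieltjes}
\text{$N$ positive definite and irreducible, $N_{ij}\le0$ for $i\ne j$}\ \Longrightarrow\ (N^{-1})_{ij}>0\text{ for all $i,j$}.
\end{equation}
Indeed, for large $s$ the matrix $D=I-N/s$ has nonnegative entries and norm less than $1$, and $N^{-1}=s^{-1}\sum_{j\ge0} D^j$.

\subsection{Invariant metrics}

The group $G$ acts linearly on $\prod\R^{m_i+1}$, whose points we write as $(x_1,\dots,x_l)$. In the simplex case, a \emph{$G$-manifold} is the unit sphere $S^n$ of this space. In the cone case, it is an increasing union of invariant open sets, each equivariantly diffeomorphic to an invariant neighborhood of the origin. All metrics are $G$-invariant.

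Where $x_i\ne0$, such a metric is a warped product with fiber $S^{m_i}$ and warping function $a_i>0$. We extend $a_i$ by zero. The function $\phi_i=a_i^2$ is smooth, being a sum of squared lengths of Killing fields. We set
\[
\psi=\min_i\phi_i,\qquad Q_{ij}=\la\na\phi_i,\na\phi_j\ra,\qquad u=\sum_i\lambda_i\phi_i\ \text{ (simplex case)}.
\]
On $\{\psi>0\}$ we have $g=g_B+\sum\phi_ig_{S^{m_i}}$ with $B$ of dimension $k$. Correspondingly $TM=\mathcal B\oplus V_1\oplus\dots\oplus V_l$, and $\na\phi_i\in\mathcal B$.

Let $S_i$ be the symmetric tensor that equals $-a_i^{-1}\na^2a_i$ on $V_i^\perp$ and vanishes on $V_i$. On $V_i^\perp$ it is the Jacobi operator of any unit vector of $V_i$, so $S_i\ge0$ if $\Rm\ge0$. The spaces $\Lambda^2V_i$ and $V_i\wedge V_j$ consist of eigenvectors of $\Rm$, with sectional curvatures
\begin{equation}\label{eq:sec}
K_i=\frac{1-|\na a_i|^2}{\phi_i},\qquad K_{ij}=-\frac{Q_{ij}}{4\phi_i\phi_j}.
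\end{equation}
Moreover,
\begin{equation}\label{eq:hess}
\na^2\phi_i=D_i-E_i,\qquad D_i=2\,da_i\otimes da_i+2|\na a_i|^2g|_{V_i},\qquad E_i=2\phi_iS_i.
\end{equation}
Under the Ricci flow, the warped product formula for $\Ric|_{V_i}$ gives
\begin{equation}\label{eq:evol}
\tl\log a_i=-\frac{m_i-1}{a_i^2},\qquad \tl\phi_i=-\beta_i-4|\na a_i|^2.
\end{equation}
Finally, any two smooth functions along a Ricci flow satisfy
\begin{equation}\label{eq:bochner}
\tl\la\na f,\na h\ra=-2\la\na^2f,\na^2h\ra+\la\na\tl f,\na h\ra+\la\na f,\na\tl h\ra.
\end{equation}

\section{Gradient estimates}

In this section we are in the simplex case. Positive constants $c,C$ depend only on $P$ and the $m_i$. In particular they do not depend on the parameter $T$ below.

\subsection{The initial metrics}

For $T>0$ let
\[
M_T=\{(x,y)\in\R^{n+1}\times\R^k:\ |x_i|^2=T+\la v_i,y\ra,\ i=1,\dots,l\},
\]
with the metric induced from Euclidean space. The projection to $x$ maps $M_T$ diffeomorphically onto the ellipsoid $\sum\lambda_i|x_i|^2=T\sum\lambda_i$. Hence $M_T$ is a $G$-manifold, $\phi_i=|x_i|^2$, and $u\equiv T\sum\lambda_i$.

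\begin{lem}\label{lem:init}
$M_T$ has positive curvature operator, and
\[
|\na a_i|^2\le\frac1{1+4\phi_i/A_{ii}},\qquad |Q_{ij}-A_{ij}|\le\frac C{1+\psi}.
\]
\end{lem}

\begin{proof}
The defining functions $F_i=|x_i|^2-\la v_i,y\ra$ have Euclidean gradients $(2x_i,-v_i)$. Their Gram matrix is
\[
N=A+4\,\mathrm{diag}(\phi_1,\dots,\phi_l).
\]
The kernel of $A$ is spanned by $(\lambda_1,\dots,\lambda_l)$, and the $\phi_i$ do not all vanish. So $N$ is positive definite, and by \eqref{eq:stieltjes} the entries $N^{ij}$ of its inverse are positive.

Let $h_i=2|dx_i|^2\ge0$ be the Euclidean Hessian of $F_i$, restricted to $TM_T$. By the Gauss equation,
\[
\Rm=\tfrac12\sum_{i,j}N^{ij}\,h_i\wedge h_j,
\]
where $\wedge$ is the Kulkarni--Nomizu product. The product of two nonnegative forms is a nonnegative operator on two-forms. The form $h=\sum h_i$ is positive definite on $TM_T$, since the projection to $x$ is an immersion. Therefore $\Rm\ge\frac12(\min N^{ij})\,h\wedge h>0$.

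A tangent vector $\xi=(\xi_x,\xi_y)$ satisfies $|da_i(\xi)|\le|\xi_x|$ and $2a_i|da_i(\xi)|\le|v_i||\xi_y|$. This gives the first inequality. Next, $\na\phi_i$ is the tangential part of $(0,v_i)$, so $Q=A-AN^{-1}A$. Since $0\le Q\le A$ and $N\ge4\psi I$, the second inequality follows.
\end{proof}

Let $g_T(t)$ be the Ricci flow starting from $M_T$. By \ref{F:BW} we can shift time so that it is defined on $[-T',0)$ and shrinks to a point at $t=0$. It is $G$-invariant and has $\Rm>0$.

\subsection{Comparison with the Bryant soliton}

\begin{lem}\label{lem:bryant}
Along $g_T(t)$ we have $|\na a_i|^2\le(1+c\phi_i)^{-1}$. In particular $|\na\phi_i|\le L$ for a constant $L$ independent of $T$.
\end{lem}

\begin{proof}
We drop the index $i$. For the Bryant soliton on $\R^{m+1}$ define $Z$ by $Z(\alpha(r))=\alpha'(r)^2$. By \ref{F:bry}, the function $(Z(a)^{-1}-1)/a^2$ is positive and has finite positive limits at $0$ and $\infty$. After rescaling the soliton we may therefore assume
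\[
(1+4a^2/A_{ii})^{-1}\le Z(a)\le(1+ca^2)^{-1}.
\]
On $\{a>0\}$ put $r=\alpha^{-1}(a)$ and $\Theta=|\na r|^2=|\na a|^2/Z(a)$. It suffices to prove $\Theta\le1$. This holds initially by Lemma \ref{lem:init}. By smoothness of the metric, $\Theta$ extends continuously with value $1$ to $\{a=0\}$.

Let $W=\log\alpha$. By \eqref{eq:evol},
\[
\tl r=b(r)+e(r)\Theta,\qquad b=-\frac{m-1}{\alpha\alpha'},\qquad e=\frac{W''}{W'}.
\]
On the tangent space of the sphere, $\na^2r=W'\Theta\, g$. Hence \eqref{eq:bochner} gives
\[
\tl\Theta\le2e\la\na r,\na\Theta\ra+2\Theta\big(b'+(e'-mW'^2)\Theta\big).
\]
The same computation applies to the Ricci flow of the Bryant soliton itself. There $\Theta\equiv1$ and $\na^2r$ has no other component, so equality holds. Thus $e'-mW'^2=-b'$, and
\[
\tl\Theta\le2e\la\na r,\na\Theta\ra-2b'\,\Theta(\Theta-1).
\]
The function $b'=(m-1)(\alpha\alpha')'/(\alpha\alpha')^2$ is positive near $r=0$, so it is bounded below on bounded intervals. On a compact time interval, $e^{-\mu t}(\Theta-1)$ therefore has no positive maximum when $\mu$ is large.
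\end{proof}

\subsection{Conservation of the Gram matrix}

Put $\Lambda_1=2L^2$ and $\Psi=\sum_i(\phi_i+\Lambda_1)^{-1}$. This function is comparable to $(1+\psi)^{-1}$. Since $\tl\phi_i\le-2$,
\begin{equation}\label{eq:Psi}
\tl\Psi\ge\sum_i\Big(\frac2{(\phi_i+\Lambda_1)^2}-\frac{2L^2}{(\phi_i+\Lambda_1)^3}\Big)\ge\sum_i\frac1{(\phi_i+\Lambda_1)^2}\ge\frac{\Psi^2}l.
\end{equation}

\begin{prop}\label{prop:gram}
Along $g_T(t)$ we have $|Q_{ij}-A_{ij}|\le C/(1+\psi)$.
\end{prop}

\begin{proof}
We compute on $\{\psi\ge1\}$ and write $\mathcal E=\sum_i|E_i|^2$. By Lemma \ref{lem:bryant}, the tensors $D_i$ in \eqref{eq:hess} satisfy $|D_i|\le C/\psi$. By \eqref{eq:evol},
\[
\na\tl\phi_i=-8\,\na^2a_i(\na a_i)=4S_i(\na\phi_i)=\frac2{\phi_i}E_i(\na\phi_i),
\]
and this has norm at most $C\sqrt{\mathcal E}/\psi$. So \eqref{eq:bochner} gives
\begin{equation}\label{eq:Qevol}
|\tl Q_{ij}|\le C(\mathcal E+\psi^{-2}).
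\end{equation}

Now we use the sign of the curvature. Since every $E_i$ is nonnegative, $\la E_i,E_j\ra\ge0$. As the $\lambda_i$ are positive, there is no cancellation in $\sum\lambda_iE_i$, and
\[
|\na^2u|^2\ge\tfrac12\Big|\sum\lambda_iE_i\Big|^2-\Big|\sum\lambda_iD_i\Big|^2\ge c\,\mathcal E-C\psi^{-2}.
\]
Using \eqref{eq:bochner} again, we obtain
\begin{equation}\label{eq:uevol}
\tl|\na u|^2\le-2|\na^2u|^2+C\sqrt{\mathcal E}/\psi\le-c\,\mathcal E+C\psi^{-2}.
\end{equation}
By \eqref{eq:Qevol} and \eqref{eq:uevol} there is a constant $C_1>0$ such that both functions
\[
F_\pm=C_1|\na u|^2\pm(Q_{ij}-A_{ij})
\]
satisfy $\tl F_\pm\le C\psi^{-2}$ on $\{\psi\ge1\}$.

We compare $F_\pm$ with $C_2\Psi$, where $C_2$ is a large constant independent of $T$.
\begin{itemize}
\item On $\{\psi\ge1\}$ we have $\tl(F_\pm-C_2\Psi)\le0$, by \eqref{eq:Psi}.
\item On $\{\psi\le1\}$ we have $F_\pm\le C\le C_2\Psi$, by Lemma \ref{lem:bryant}.
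\item At the initial time $\na u=0$, so $F_\pm\le C_2\Psi$ by Lemma \ref{lem:init}.
\end{itemize}
The maximum principle gives $F_\pm\le C_2\Psi$ everywhere, which proves the claim.
\end{proof}

\begin{lem}\label{lem:time}
We have $T'\ge cT$. For every $t\in[-T',0)$,
\[
\min u(\cdot,t)\le C|t|,\qquad \max\psi(\cdot,t)\ge|t|/l-\Lambda_1.
\]
\end{lem}

\begin{proof}
Each $\phi_i$ is $L$-Lipschitz and has a zero, and the diameter tends to $0$ as $t\to0$. Hence $u\to0$. Since $\tl u\ge-C$, the maximum principle gives $\min u(\cdot,t)\le C|t|$. At $t=-T'$ this is the bound $T'\ge cT$.

By \eqref{eq:Psi}, and because $\Psi$ stays finite on $[t,0)$, we have $\min\Psi(\cdot,t)\le l/|t|$. This implies the last inequality.
\end{proof}

\section{Geometry of the time slices}

We now allow both the simplex case and the cone case.

\begin{defn}
A complete metric on a $G$-manifold is \emph{controlled}, with constant $\Gamma$, if
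\[
\Rm\ge0,\qquad|\na a_i|^2\le\frac1{1+\phi_i/\Gamma},\qquad|Q_{ij}-A_{ij}|\le\frac\Gamma{1+\psi}.
\]
\end{defn}

In this section constants may also depend on $\Gamma$. On a controlled manifold the $\phi_i$ are uniformly Lipschitz. By \eqref{eq:sec}, and since $\sum\lambda_iv_i=0$,
\begin{equation}\label{eq:lower}
R\ge\frac1{\Gamma+\psi},\qquad\text{and in the simplex case}\quad|\na u|^2\le\frac C{1+\psi}.
\end{equation}

Write $\Omega_\Lambda=\{\psi\ge\Lambda\}$. The Gram matrix of the vectors $\na\phi_i\in\mathcal B$ is close to $A$ when $\psi$ is large. So we can fix $\Lambda_0\ge1$ such that the following hold on $\Omega_{\Lambda_0}$.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} For each set $I$ of at most $k$ indices there is $\xi\in\mathcal B$ with $|\xi|\le C$ and $d\phi_i(\xi)=1$ for $i\in I$.
\item\label{V2} In the simplex case, each unit vector $e\in\mathcal B$ has $d\phi_i(e)\le-c$ for some $i$.
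\item\label{V3} Define $Y:M/G\to\R^k$ by $\la v_i,Y\ra=\phi_i$ for $i\le k$. On $\Omega_\Lambda/G$ with $\Lambda\ge\Lambda_0$, it is a local diffeomorphism whose differential distorts lengths by a factor $1+O(\Lambda^{-1})$, which lies between $1/2$ and $2$.
\end{enumerate}
Since $M/G$ is complete, a segment in $\R^k$ can be lifted through $Y$ for as long as the lift stays in $\Omega_{\Lambda_0}/G$.

\subsection{Diameter and volume}

\begin{lem}\label{lem:geom}
Let $(M,g)$ be controlled and let $\Lambda\ge\Lambda_0$.
\begin{enumerate}[label=(\alph*)]
\item $\Omega_\Lambda/G$ is convex in $M/G$.
\item If $\Omega_\Lambda\ne\emptyset$, then every point of $M$ lies within distance $C\Lambda$ of $\Omega_\Lambda$.
\item In the simplex case, $\diam M\le Cu(z)$ for every $z\in\Omega_{\Lambda_0}$.
\item If $\Omega_{2\Lambda_0}\ne\emptyset$, then $\Vol B(x,1)\ge c$ for all $x$, and $g$ is $\kappa$-noncollapsed for a uniform $\kappa>0$.
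\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma:[0,d]\to M$ be a shortest unit speed geodesic between two orbits, with $z=\gamma(0)\in\{\psi>0\}$. It is orthogonal to the orbits. The isotropy group of an interior point fixes all of $\gamma$, so $\psi>0$ in the interior. Since $S_i\ge0$, each $a_i\circ\gamma$ is concave. This proves (a). It also shows that
\begin{equation}\label{eq:concave}
d\phi_i(\dot\gamma(0))\le-c\quad\Longrightarrow\quad d\le2\phi_i(z)/c.
\end{equation}
By \ref{V2} and \eqref{eq:concave}, every point lies within distance $Cu(z)$ of the orbit of $z\in\Omega_{\Lambda_0}$. This orbit has diameter at most $C\sqrt{u(z)}$, so (c) follows.

For (b), take $x\notin\Omega_\Lambda$, a nearest point $z\in\Omega_\Lambda$, and a shortest geodesic $\gamma$ from $z$ to $x$. Put $e=\dot\gamma(0)$ and $I=\{i:\phi_i(z)=\Lambda\}$. By \eqref{eq:concave}, it is enough to find $i\in I$ with $d\phi_i(e)\le-c$. If $I$ has more than $k$ elements, this is \ref{V2}. Otherwise take $\xi$ from \ref{V1}, and suppose that $d\phi_i(e)>-\ep$ for all $i\in I$, where $\ep=1/(2C)$. Then $e+\ep\xi$ points into $\Omega_\Lambda$ and makes an acute angle with $e$. This contradicts the choice of $z$.

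For (d), let $z\in\Omega_{2\Lambda_0}$ and $r\le c\sqrt{\psi(z)}$. On $B(z,r)$ each $\phi_i$ differs from $\phi_i(z)$ by at most a factor $2$. Lifting radial segments through $Y$, we see that $B(z,r)$ contains the product of a region of the base of volume $cr^k$ with a ball of radius $cr$ in each sphere. Hence
\begin{equation}\label{eq:vol}
\Vol B(z,r)\ge cr^n.
\end{equation}
By (b) and Bishop--Gromov comparison, $\Vol B(x,r)\ge c(r_0)r^n$ for all $x$ and all $r\le r_0$. If $|\Rm|\le r^{-2}$ at $x$ and $r\ge r_0$, with $r_0$ a large constant, then $\psi(x)\ge cr^2\ge2\Lambda_0$ by \eqref{eq:lower}. So \eqref{eq:vol} applies to $B(x,cr)$.
\end{proof}

\subsection{Strict positivity}

\begin{lem}\label{lem:pos}
There is $\Lambda_2$ with the following property. If $(M,g)$ is controlled, $\Omega_{\Lambda_2}\neq\emptyset$, and the image $\mathfrak h$ of $\Rm$ is a parallel bundle of Lie subalgebras, then $\Rm>0$.
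\end{lem}

\begin{proof}
Choose $\Lambda_2\ge\Lambda_0$ so that $Q_{ij}<0$ on $\Omega_{\Lambda_2}$ whenever $A_{ij}<0$, and work at a point of $\Omega_{\Lambda_2}$. By \eqref{eq:sec}, $\mathfrak h$ contains every $\Lambda^2V_i$, and it contains $V_i\wedge V_j$ whenever $A_{ij}<0$. Since $A$ is irreducible, these spaces generate $\Lambda^2V$, where $V=\bigoplus V_i$.

Let $e,e'$ be local orthonormal sections of $V_i$. Then $e\wedge e'$ is a section of $\mathfrak h$, and
\[
\na_e(e\wedge e')\equiv-\na\log a_i\wedge e'\pmod{\Lambda^2V_i}.
\]
Thus $\na\phi_i\wedge e'\in\mathfrak h$. Taking brackets with $\Lambda^2V$, and using that the $\na\phi_i$ span $\mathcal B$, we get $\mathcal B\wedge V\subset\mathfrak h$. Brackets of these elements give $\Lambda^2\mathcal B$. So $\mathfrak h=\Lambda^2TM$.
\end{proof}

\subsection{Asymptotics}

\begin{prop}\label{prop:asym}
Let $(M,g(t))_{t\le0}$ be a $\kappa$-solution whose time slices are controlled with a common constant. Then (i) and (ii) of Theorem \ref{thm:main1} hold, for every base point.
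\end{prop}

\begin{proof}
Write $\tau=|t|$ and let $(p,0)$ be the base point. Constants may now depend on the solution and on $p$.

\textbf{Step 1: $c\tau\le\phi_i(q_t,t)\le C\tau$ for large $\tau$.} The lower bound follows from \ref{F:shr} and \eqref{eq:lower}. Since $R\ge0$ and $g(s)\ge g(0)$ for $s\le0$, the reduced distance of $q_t$ is at least $d_{g(0)}(p,q_t)^2/(4\tau)$. So $d_{g(0)}(p,q_t)\le C\sqrt\tau$. The curvature is bounded, so by \cite[Lemma 8.3(b)]{P} distances change at a bounded rate. Hence $q_t$ lies within $g(t)$-distance $C\tau$ of a fixed zero of $\phi_i$, and the upper bound follows.

\textbf{Step 2: proof of (i).} Fix $\rho>0$. On $B_{g(t)}(q_t,2\rho\sqrt\tau)$ each $\phi_i/\tau$ varies by $O(\tau^{-1/2})$. By \ref{V3} and lifting, $Y$ has a $(1+o(1))$-bi-Lipschitz local inverse on the Euclidean ball of radius $\rho\sqrt\tau$ about $Y(q_t)$. Its image contains the ball of radius $\rho\sqrt\tau/2$ about $q_t$ in $M/G$.

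It follows that each limit in \ref{F:shr} is isometric to a product of round spheres $S^{m_i}$ with $\R^k$. The squared radii are the limits of $\phi_i(q_t,t)/\tau$. On each of these totally geodesic spheres the shrinker equation makes $\na^2f$ a constant multiple of the metric, and by compactness the multiple is zero. Therefore
\begin{equation}\label{eq:radii}
\phi_i(q_t,t)/\tau\to\beta_i,
\end{equation}
and (i) holds.

\textbf{Step 3: proof of (ii).} Define $y:M/G\to\R^k$ by $\la v_i,y\ra=\phi_i/\tau-\beta_i$ for $i\le k$. Then $y(q_t)\to0$. We claim that, uniformly on $M$,
\begin{equation}\label{eq:affine}
\phi_i/\tau=\la v_i,y\ra+\beta_i+o(1),\qquad i=1,\dots,l.
\end{equation}
Only $i=l$ in the simplex case needs proof. There the error equals $(u/\tau-\sum\lambda_j\beta_j)/\lambda_l$, which tends to $0$ at $q_t$ by \eqref{eq:radii}. We have $\diam M\le C\tau$ by Lemma \ref{lem:geom}(c), and $|\na u|\le C\tau^{-1/4}$ on $\Omega_{\sqrt\tau}$ by \eqref{eq:lower}. By Lemma \ref{lem:geom}(a),(b), the oscillation of $u$ on $M$ is $O(\tau^{3/4})$. This proves \eqref{eq:affine}.

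Now use the metric $\tau^{-2}g(t)$. For small $\ep>0$ let $P_\ep=\{\la v_i,\cdot\ra+\beta_i>\ep\text{ for all }i\}$ and $X_\ep=\Omega_{2\ep\tau}/G$. By \eqref{eq:affine}, for large $\tau$,
\[
X_\ep\subset y^{-1}(P_\ep)\subset\Omega_{\ep\tau/2}/G.
\]
By \ref{V3} and lifting, $y^{-1}(P_\ep)\to P_\ep$ is a covering whose differential distorts lengths by a factor $1+o(1)$. Since $P_\ep$ is convex, the component containing the connected set $X_\ep$ is mapped diffeomorphically onto $P_\ep$.

Both $X_\ep$ and $P_\ep$ are convex. Hence $y$ is $(1+o(1))$-bi-Lipschitz on $X_\ep$, and $P_{3\ep}\subset y(X_\ep)\subset P_\ep$. The set $X_\ep$ is $C\ep$-dense in $M/G$ by Lemma \ref{lem:geom}(b), and $P_{3\ep}$ is $C\ep$-dense in $P$. Finally, orbits at bounded distance from $q_t$ have diameter $O(\tau^{-1/2})$. Letting $\tau\to\infty$ and then $\ep\to0$ proves (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}

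By Lemma \ref{lem:bryant} and Proposition \ref{prop:gram}, all time slices of all the flows $g_T(t)$ are controlled with one constant. By Lemma \ref{lem:time} there is $t_0>0$, independent of $T$, such that $\Omega_{2\Lambda_0}\ne\emptyset$ at every time $t\le-t_0$.

At such a time, Lemma \ref{lem:geom}(d) shows that the metric is $\kappa$-noncollapsed and that unit balls have volume at least $c$. By \ref{F:vol},
\[
|\Rm|\le C\quad\text{on }S^n\times[-T'+C,-t_0].
\]
By Lemma \ref{lem:geom}(b), a minimum point of $u$ lies within distance $C$ of some $z\in\Omega_{\Lambda_0}$. Then $u(z)\le C|t|$ by Lemma \ref{lem:time}, and Lemma \ref{lem:geom}(c) gives $\diam g_T(t)\le C|t|$.

Let $T\to\infty$, so that $T'\to\infty$. The Killing fields of the $G$-action have length at most $C\max_i a_i$, which is bounded in terms of the diameter. By \ref{F:cpt}, a subsequence of the flows converges equivariantly to a Ricci flow on $S^n\times(-\infty,-t_0)$. The limit has bounded curvature, and its time slices are controlled and $\kappa$-noncollapsed. After a shift of time it is a $\kappa$-solution $g(t)$, $t\le0$. By Lemma \ref{lem:time} it satisfies
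\begin{equation}\label{eq:deep}
\max\psi(\cdot,t)\to\infty\quad\text{as }t\to-\infty.
\end{equation}
By \ref{F:smp}, \eqref{eq:deep} and Lemma \ref{lem:pos}, $\Rm>0$ at a sequence of times tending to $-\infty$, and hence at all times. Proposition \ref{prop:asym} gives (i) and (ii). \qed

\section{Proof of Theorem \ref{thm:main2}}

We are in the cone case. By \eqref{eq:stieltjes}, the numbers $\lambda_i=\sum_j(A^{-1})_{ij}$ are positive. Put
\[
v_{l+1}=-\sum_{i\le l}\lambda_iv_i,\qquad \lambda_{l+1}=1,\qquad m_{l+1}=2.
\]
Then $\la v_{l+1},v_i\ra=-1$ for $i\le l$, so these data define a non-obtuse simplex in $\R^l$. Let $\hat g(t)$ be the corresponding $\kappa$-solution on $S^{n+2}$ constructed in Section 5. It is invariant under $G\times O(3)$. Let $p$ be a point with $x_1=\dots=x_l=0$. It is fixed by $G$.

\textbf{Step 1: $\phi_{l+1}(p,t)\to\infty$ as $t\to-\infty$.} Applying Lemma \ref{lem:geom}(b),(c) to a point of $\Omega_{\Lambda_0}$ near $p$, we find
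\[
\diam\hat g(t)\le C\big(1+\phi_{l+1}(p,t)\big).
\]
The diameter tends to infinity by \eqref{eq:deep}, because $\phi_1$ is uniformly Lipschitz and vanishes at $p$.

\textbf{Step 2: the limit flow.} Let $M'$ be the open hemisphere on which $x_{l+1}$ is a positive multiple of $x_{l+1}(p)$. It is totally geodesic and $G$-equivariantly diffeomorphic to $\R^n$. On $\{x_{l+1}\ne0\}=M'\times S^2$ we have
\[
\hat g=g'+\phi_{l+1}g_{S^2},\qquad\partial_tg'=-2\Ric_{g'}-4S_{l+1}.
\]
The metrics $g'$ inherit from $\hat g$ the inequality $\Rm\ge0$, bounds on the curvature and its derivatives, and a lower bound on the injectivity radius at $p$. By Step 1 and the Lipschitz bound, $\phi_{l+1}\to\infty$ uniformly at bounded distance from $p$. In particular, balls of any fixed radius about $p$ are eventually relatively compact in $M'$.

Let $w=\log a_{l+1}$. Then $\na w\to0$ at bounded distance from $p$. The tensor $S_{l+1}=-\na^2w-dw\otimes dw$ on $M'$ is a component of the curvature of $\hat g$, so its derivatives are bounded. Hence it tends to zero locally smoothly. Also $K_{l+1}\to0$ there.

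Consequently, for some sequence $t_j\to-\infty$, the families $(M',g'(t_j+t),p)$ converge equivariantly to a complete eternal Ricci flow $(M,g(t),p)$ with bounded curvature. Here $M$ is a $G$-manifold in the sense of the cone case, and the scalar curvatures of $\hat g(t_j+t)$ converge to that of $g(t)$.

The estimates for $\hat g$ pass to the limit, and $\phi_{l+1}$ drops out of the minimum defining $\psi$. So the time slices of $g(t)$ are controlled. For each $\Lambda\ge\Lambda_0$, Lemma \ref{lem:geom}(b) and \eqref{eq:deep} provide points with $\psi\ge\Lambda$ within distance $C\Lambda$ of $p$ before passing to the limit. Hence $\Omega_\Lambda\ne\emptyset$ in $(M,g(t))$ for all $\Lambda$ and $t$.

By Lemma \ref{lem:geom}(d), $g(t)$ is $\kappa$-noncollapsed. By \ref{F:smp} and Lemma \ref{lem:pos}, it has $\Rm>0$. Since $\psi$ is unbounded, $M$ is noncompact, and so it is diffeomorphic to $\R^n$ by \cite{GM}.

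\textbf{Step 3: the limit is a soliton.} By \ref{F:har}, $R_{\hat g}(p,t)$ is nondecreasing in $t$. So it has a limit $R_\infty$ as $t\to-\infty$, and $R_g(p,t)=R_\infty$ for all $t\in\R$. Apply \ref{F:har} to $g$ with $x'=p$ and let $t'\to\infty$. This gives $R_g\le R_\infty$ everywhere. By \ref{F:et}, $g(t)$ is a steady gradient soliton. Finally, Proposition \ref{prop:asym} gives (i) and (ii). \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
Proposition \ref{prop:asym} applies to every base point and every final time. Hence two of our solutions that agree up to isometry, time translation and parabolic rescaling have similar pointed polyhedra $(P,0)$. For a steady soliton with $\Ric>0$, the metric determines the gradient of the potential through $\na R=\pm2\Ric(\na f)$, and hence it determines the flow. So homothetic solitons also have similar pointed polyhedra.

For fixed $m_i$, the pointed polyhedron up to similarity determines $A$ up to scaling and finitely many relabelings. Positive definite matrices with negative off-diagonal entries form an open set of dimension $l(l+1)/2$. The singular positive semidefinite ones form a hypersurface of dimension $l(l+1)/2-1$, and they correspond to simplices. Taking $m_1=\dots=m_{l-1}=2$, and $m_l\ge2$ so that the dimension is $n$, we obtain (a) and (b).

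For (c), take $m_i=m$, $A_{ii}=1$ and $A_{ij}=-s$ for $i\ne j$, with $0<s<1/(l-1)$. Permutations of $v_1,\dots,v_l$ are induced by isometries of $\R^l$ that fix $v_{l+1}$. So the whole construction can be carried out with $G$ replaced by its semidirect product with the symmetric group. This larger group fixes $p$ and acts irreducibly on $T_pM$. Therefore $\na f(p)=0$, and $\Ric$ at $p$ is a multiple of $g$. Different values of $s$ give different dihedral angles.
\end{proof}

\section{Further discussion}

Among $G$-invariant metrics, our hypotheses on $P$ are forced by the curvature condition. The isotropic curvature of an orthonormal frame with $e_1,e_2\in V_i$ and $e_3,e_4\in V_j$ is
\[
4K_{ij}=-\frac{Q_{ij}}{\phi_i\phi_j}.
\]
So weakly PIC already requires $Q_{ij}\le0$, which excludes obtuse dihedral angles. PIC requires the $l$ vectors $\na\phi_i\in\mathcal B$ to make pairwise obtuse angles, which is possible only if $k\ge l-1$. Thus the Euclidean factor in Theorem \ref{thm:main1} has the least possible dimension in this class. The same formula shows that this isotropic curvature is $O(t^{-2})$ at $q_t$, while $R$ is comparable to $|t|^{-1}$. So our solutions do not have uniformly PIC, in agreement with Theorem \ref{thm:known} and \cite{BDNS}.

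We do not prove the conjectures of Cho and Li. Our examples are consistent with them, and show what a classification under PIC would have to contain. Nor do we prove that the solution attached to $(P,0)$ is unique or depends continuously on $P$. We expect the following.

\begin{conj}
A simply connected $\kappa$-solution with positive curvature operator and asymptotic shrinker $S^{m_1}\times\dots\times S^{m_l}\times\R^{l-1}$, where $l\ge2$, is one of the solutions of Theorem \ref{thm:main1}, up to isometry and time translation. It is determined by the pointed simplex $(P,0)$ with its facets labeled by the $m_i$.
\end{conj}

\begin{conj}
If $S^{m_1}\times\dots\times S^{m_l}\times\R^k$ is the asymptotic shrinker of a $\kappa$-solution with PIC, then $k\ge l-1$. Every $k\ge l-1$ occurs.
\end{conj}

\end{document}
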